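\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\title{The sharp van der Corput inequality for squares}
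\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\gamma(N,K)$ be the least constant term of a nonnegative polynomial
$P(\theta)=a_0+\sum_{1\le n\le\sqrt N}a_n\cos(2\pi n^2\theta)$ with $P(0)=1$ and $\sum|a_n|\le K$. We give matching upper and lower bounds for $\gamma(N,K)$ for all $1\le K\le\infty$. For $K\le\exp(c\sqrt{\log N})$ we show that
\[
 \gamma(N,K)\asymp\frac1{K\log N}.
\]
For larger $K$, up to $\exp(\log N/(\log\log N)^2)$, we show that
\[
 \gamma(N,K)=\exp\Biggl(-\frac\pi2\sqrt{\log N\Bigl(\log\frac{(\log K)^2}{\log N}+O(1)\Bigr)}\Biggr),
\]
and increasing $K$ further affects only the $O(1)$ term. In particular,
\[
 \gamma(N,\infty)=\exp\Bigl(-\frac\pi2\sqrt{\log N\,\bigl(\log\log N-4\log\log\log N+O(1)\bigr)}\Bigr).
\]
This sharpens a theorem of Fan and Lott, who found the order of magnitude of the last exponent. We deduce sharp bounds for the atom at zero of a probability measure whose Fourier coefficients at the squares up to $N$ are small.
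\end{abstract}

\tableofcontents

\section{Introduction}
Furstenberg~\cite{Fur} and S\'ark\"ozy~\cite{Sar} proved that a set $\cA\subseteq[N]$ with no nonzero square difference has size $o(N)$. Green and Sawhney~\cite{GS} obtained the bound $|\cA|\ll N\exp(-c\sqrt{\log N})$ by a density increment argument. A second route to such bounds, due to Kamae and Mend\`es France~\cite{KM} and Ruzsa~\cite{Ruz}, is the van der Corput method; see~\cite[Chapter~2]{Mon}. By a \emph{witness} we mean a real trigonometric polynomial
\[
 P(\theta)=a_0+\sum_{1\le n\le\sqrt N}a_n\cos(2\pi n^2\theta),
 \qquad P\ge0,\qquad P(0)=1.
\]
Integrating a witness against a probability measure $\mu$ on $\T$ gives the van der Corput inequality
\begin{equation}\label{eq:vdc}
 \mu(\{0\})\le a_0+\sum_{1\le n\le\sqrt N}|a_n|\,|\widehat\mu(n^2)|,
\end{equation}
and a suitable choice of $\mu$ yields $|\cA|\ll a_0N$.

Two features of $P$ enter~\eqref{eq:vdc}: its constant term, and the norm $\|P\|=\sum_{n\ge0}|a_n|$. The norm matters as soon as the coefficients $\widehat\mu(n^2)$ are small without being zero. For $1\le K\le\infty$ we therefore define
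\[
 \gamma(N,K)=\min\{a_0:\ P\text{ is a witness and }\|P\|\le K\}.
\]
The minimum exists because $P=1$ is a witness and every witness has $|a_n|\le2a_0$. The case $K=1$ is that of nonnegative coefficients.

Slijep\v{c}evi\'c~\cite{Sli} constructed witnesses with $a_0\ll(\log N)^{-1/3}$, and recorded Ruzsa's lower bound $\gamma(N,1)\gg1/\log N$. With signed coefficients, Fan and Lott~\cite{FL} recently proved that
\begin{equation}\label{eq:FL}
 \exp\bigl(-C\sqrt{\log N\log\log N}\bigr)\le\gamma(N,\infty)\le\exp\bigl(-c\sqrt{\log N\log\log N}\bigr)
\end{equation}
for some absolute $c,C>0$. The squares thus behave differently from the shifted primes and the cubes, for which power savings were obtained by Green~\cite{Gre} and by Fan, Lott, Magyar, Matolcsi, and Ruzsa~\cite{FLMMR}.

Our main theorem replaces~\eqref{eq:FL} by an asymptotic formula for the exponent which is uniform in $K$.

\begin{theorem}\label{thm:main}
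Let $N$ be sufficiently large, let $1\le K\le\infty$, and put
\begin{equation}\label{eq:A}
 A=\log\left(2+\min\left\{\frac{\log K}{\sqrt{\log N}},\ \frac{\sqrt{\log N}}{(\log\log N)^2}\right\}\right).
\end{equation}
Then, with an absolute implied constant,
\begin{equation}\label{eq:main}
 \log\frac1{\gamma(N,K)}=\pi\sqrt{\frac{A\log N}2}+O\left(\sqrt{\frac{\log N}A}\right).
\end{equation}
\end{theorem}

Taking $K=\infty$ gives both the leading term and the second-order term of the exponent in~\eqref{eq:FL}.

\begin{corollary}\label{cor:free}
For all sufficiently large $N$,
\[
 \gamma(N,\infty)=\exp\Bigl(-\frac\pi2\sqrt{\log N\,\bigl(\log\log N-4\log\log\log N+O(1)\bigr)}\Bigr).
\]
\end{corollary}

When $\log K\ll\sqrt{\log N}$, formula~\eqref{eq:main} says only that the exponent is $O(\sqrt{\log N})$. For small $K$ we determine $\gamma(N,K)$ itself up to a constant factor.

\begin{theorem}\label{thm:small}
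There is an absolute constant $c>0$ such that, for all sufficiently large $N$,
\[
 \gamma(N,K)\asymp\frac1{K\log N}\qquad\text{uniformly for }1\le K\le\exp\bigl(c\sqrt{\log N}\bigr).
\]
The lower bound holds for every $K\ge1$.
\end{theorem}

So witnesses with $\|P\|\le a_0^{-O(1)}$ reach the Green--Sawhney scale $\exp(-c\sqrt{\log N})$ and go no further. The extra factor $\sqrt{\log\log N}$ in~\eqref{eq:FL} requires $\|P\|\ge\exp((\log N)^{1/2+c'})$ for some $c'>0$.

The two theorems give the optimal form of~\eqref{eq:vdc}.

\begin{corollary}\label{cor:measure}
For $0\le\eta\le1$, let $\Gamma(N,\eta)$ be the supremum of $\mu(\{0\})$ over probability measures $\mu$ on $\T$ with $|\widehat\mu(n^2)|\le\eta$ for $1\le n\le\sqrt N$. If $N$ is sufficiently large and $\eta\ge\exp(-c\sqrt{\log N})$, then
\[
 \Gamma(N,\eta)\asymp\eta+\sqrt{\frac\eta{\log N}}.
\]
For every $\eta\in[0,1]$, the quantity $\log(1/\Gamma(N,\eta))$ is given by the right side of~\eqref{eq:main} with $K=1/\eta$.
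\end{corollary}

\begin{corollary}\label{cor:sets}
There is an absolute constant $c>0$ with the following property. If $N$ is sufficiently large and $\cA\subseteq[N]$ has density $\alpha\ge\exp(-c\sqrt{\log N})$, then for some $n\ge1$,
\[
 |\cA\cap(\cA+n^2)|\gg\min\{\alpha^2,\ \alpha^3\log N\}\,N.
\]
\end{corollary}

We work in the framework of Fan and Lott~\cite{FL}, which develops the averaging over dilations of~\cite{Sli,NS}. From~\cite{FL} we take the use of signed weights on dilations, the idea of mixing multiplicative probability models so that the complete sums lie in a sector, and the use of Harnack's inequality for lower bounds. Geometric laws for prime exponents appear in both~\cite{FL} and~\cite{FLMMR}. We add three ingredients. The first is a negative binomial model that uses almost the whole admissible sector. The second is to replace the truncation of divisor sums by extrapolation from probability measures, which controls $\|P\|$ and permits dilations of size nearly $\sqrt N$. The third is a family of test measures, built from Poisson probabilities at complex times, which matches the construction.

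\begin{remark}
We do not determine the $O(1)$ term in Corollary~\ref{cor:free}. For $\log K\asymp\sqrt{\log N}$ beyond the range of Theorem~\ref{thm:small}, we obtain only $\log(1/\gamma(N,K))\asymp\sqrt{\log N}$. A preprint of OpenAI~\cite{OAI} claims a power saving in the Furstenberg--S\'ark\"ozy theorem. By~\eqref{eq:FL}, such a bound cannot come from a witness, and we neither use nor improve it.
\end{remark}

\section{Notation and conventions}
\begin{itemize}[leftmargin=*]
\item We write $[N]=\{1,\dots,N\}$, $\T=\R/\Z$, $e(x)=e^{2\pi ix}$, and $\widehat\mu(m)=\int e(m\theta)\,d\mu(\theta)$. Throughout, $N$ is sufficiently large and
\[
 L=\log N.
\]
All implied constants are absolute.

\item The letter $p$ denotes a prime, $\nu_p$ is the $p$-adic valuation, and $\Omega(D)=\sum_p\nu_p(D)$. We write $(v,v')$ and $[v,v']$ for the greatest common divisor and least common multiple, and $x_+=\max(x,0)$. Chebyshev's estimates, such as $\sum_{p\le x}(\log p)/\sqrt p\ll\sqrt x$, are used without comment.

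\item For $\xi\in\Q$ with denominator $q$, put $G(\xi)=q^{-1}\sum_{x\bmod q}e(\xi x^2)$. Then $|G(\xi)|\le\sqrt{2/q}$, and this bound persists if a linear term $\ell x/q$ with $\ell\in\Z$ is added to the phase.

\item Write $\xi\equiv\sum_{p\mid q}\xi_p\pmod1$, where $\xi_p$ has denominator $p^{\nu_p(q)}$, and put $d_p=\lceil\nu_p(q)/2\rceil$. The Chinese remainder theorem gives
\begin{equation}\label{eq:factor}
 G(\xi v^2)=\prod_{p\mid q}g_p(\nu_p(v)),\qquad g_p(j)=G(\xi_pp^{2j}).
\end{equation}
We have $g_p(j)=1$ for $j\ge d_p$. For $1\le l\le d_p$, the evaluation of quadratic Gauss sums gives $|g_2(d_2-l)|\le2^{1-l}$ when $p=2$, and for odd $p$ it gives
\begin{equation}\label{eq:gauss}
 g_p(d_p-l)=\zeta_p\,p^{1/2-l},\qquad
 \zeta_p=\begin{cases}
 p^{-1/2},&\nu_p(q)\text{ even},\\
 \pm1,&\nu_p(q)\text{ odd},\ p\equiv1\pmod4,\\
 \pm i,&\nu_p(q)\text{ odd},\ p\equiv3\pmod4,
 \end{cases}
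\end{equation}
where $\zeta_p$ does not depend on $l$. We also use~\eqref{eq:factor} to define $G(\xi v^2)$ when $v$ is a formal product of infinitely many prime powers.
\end{itemize}

\section{Designing the van der Corput witness}\label{sec:design}
If the dilation $v$ receives weight $\lambda_v$, then the complete sum at a rational point $\xi$ is $\sum_v\lambda_vG(\xi v^2)$. We first choose an ideal probability distribution for $v$, paying no attention to the size of $v$. Afterwards we imitate it by signed weights on integers below $\sqrt N$.

For a prime $p$ and real $t\ge0$, put $\rho=p^{-1/2}$ and consider the negative binomial law
\[
 f_{p,t}(j)=\binom{t+j-1}j\rho^j(1-\rho)^t,\qquad
 \beta_{p,t}(j)=\sum_{l\ge j}f_{p,t}(l)\qquad(j\ge0).
\]
For integral $t$, it counts the heads before the $t$th tail when heads have probability $\rho$. A variable $\be$ with this law has $\E z^{\be}=((1-\rho)/(1-\rho z))^t$. Hence the parameters add under convolution, so $\beta_{p,t}(j)$ is nondecreasing in $t$. The generating function also gives
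\begin{gather}
 \E\binom{\be}j=\binom{t+j-1}j(\sqrt p-1)^{-j},\label{eq:factorial}\\
 \log\E p^{\sigma\be}\ll\frac{\sigma t\log p}{\sqrt p}
 \qquad(0<\sigma\le1/4,\ p^\sigma\le e^3).\label{eq:mgf}
\end{gather}

Let $\epsilon>0$ be small. For $t\ge1$, let $\bv_t=\prod_pp^{\be_p}$ be the random formal product whose exponents are independent and distributed as follows.
\begin{enumerate}[label=(\alph*)]
\item If $p\le\epsilon^{-8}$, then $\PP(\be_p\ge j)=\exp(-\epsilon^8j)$.
\item If $p>\epsilon^{-8}$, then $\be_p$ has law $f_{p,t_p}$, where $t_p=1$ for $p\equiv1\pmod4$ and $t_p=t$ for $p\equiv3\pmod4$.
\end{enumerate}
We mix these models over integers $t\ge t_0=\lceil\epsilon^{-4}\rceil$. Put
\[
 \kappa=\frac\pi2-8\epsilon,\qquad
 w_t=(1-e^{-\kappa})e^{-\kappa(t-t_0)},\qquad
 C(\xi)=\sum_{t\ge t_0}w_t\,\E G(\xi\bv_t^2).
\]
Thus $C(0)=1$ and $|C(\xi)|\le1$. The reason for this choice is that the argument of $\E G(\xi\bv_t^2)$ is essentially bounded by the logarithmic growth rate, in $t$, of $\PP(q\mid\bv_t^2)$. Values of $t$ where that rate noticeably exceeds $\kappa$ are outweighed by later values. Section~\ref{sec:sector} turns this into the following statement.

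\begin{proposition}\label{prop:sector}
There is an absolute constant $0<\epsilon_0\le1/20$ such that, if $0<\epsilon\le\epsilon_0$ and $\xi\in\Q$, then either $C(\xi)=0$ or $|\arg C(\xi)|\le\pi/2-\epsilon$.
\end{proposition}

The next proposition, proved in Section~\ref{sec:poisson}, lists what we need from the signed weights.

\begin{proposition}\label{prop:transfer}
Let $0<\epsilon\le\epsilon_0$, $0<\delta\le1/2$, and $B\ge1$. Suppose that real numbers $\lambda_v$ $(v\in\N)$ satisfy
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sum_v|\lambda_v|\le B$;
\item $|\sum_v\lambda_vG(\xi v^2)-C(\xi)|\le\delta$ for every $\xi\in\Q$ with denominator at most $N$;
\item $[v,v']\le(\delta/B)^{10/\epsilon}\sqrt N/L$ whenever $\lambda_v\lambda_{v'}\ne0$.
\end{enumerate}
Then there is a witness with $a_0\ll\delta$ and $\|P\|\ll B$. If every $\lambda_v$ is nonnegative, we can take $\|P\|=1$.
\end{proposition}

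We construct such weights in two ways, in Sections~\ref{sec:small} and~\ref{sec:large}. The outcomes are as follows.

\begin{proposition}\label{prop:small}
There are absolute constants $c_0,C_0>0$ such that, whenever $\exp(-c_0\sqrt L)\le\delta\le C_0/L$, some witness has $a_0\ll\delta$ and $\|P\|\ll1/(\delta L)$. If $\delta=C_0/L$, we can take $\|P\|=1$.
\end{proposition}

\begin{proposition}\label{prop:large}
Let $A_0$ be a sufficiently large absolute constant, and suppose that
\begin{equation}\label{eq:range}
 A\ge A_0,\qquad e^A\le\sqrt L/(\log L)^2.
\end{equation}
Then some witness has $\log\|P\|\ll e^A\sqrt L$ and $a_0\le\exp\bigl(-\pi\sqrt{AL/2}+O(\sqrt{L/A})\bigr)$.
\end{proposition}

\begin{proof}[Proof of the upper bounds for $\gamma(N,K)$ assuming Propositions~\ref{prop:small} and~\ref{prop:large}]
For bounded $K$, the upper bound in Theorem~\ref{thm:small} follows from Proposition~\ref{prop:small} with $\delta=C_0/L$. For larger $K\le\exp(c_0\sqrt L/2)$, take $\delta$ to be a large constant multiple of $1/(KL)$.

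Now let $A$ be given by~\eqref{eq:A}. If $A$ is bounded, then $\gamma(N,K)\le1$ suffices for Theorem~\ref{thm:main}. Otherwise, apply Proposition~\ref{prop:large} with $A$ reduced by a large absolute constant. Then~\eqref{eq:range} holds and $\|P\|\le K$, while $\sqrt{AL}$ changes by $O(\sqrt{L/A})$.
\end{proof}

The lower bounds are proved in Appendix~\ref{sec:lower}.

\section{Proving the sector estimate}\label{sec:sector}
We begin with one prime.

\begin{lemma}\label{lem:local}
Let $p\mid q$ be odd. For integers $t\ge1$, put $\phi_{p,t}=1-\beta_{p,t-1}(d_p)/\beta_{p,t}(d_p)$. If $\be$ has law $f_{p,t}$, then
\begin{equation}\label{eq:local}
 \E g_p(\be)=\beta_{p,t}(d_p)(1+\zeta_p\psi)\qquad\text{for some }0\le\psi\le\phi_{p,t}\le1.
\end{equation}
Moreover,
\begin{equation}\label{eq:slow}
 \phi_{p,t+1}\ge(1-p^{-1/2})(1-1/t)\,\phi_{p,t}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the subscript $p$. The difference $\beta_t(d)-\beta_{t-1}(d)$ is the probability that exactly $t-1$ tails precede the $d$th head. Therefore
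\begin{equation}\label{eq:difference}
 \beta_t(d)\phi_t=\binom{t+d-2}{d-1}\rho^d(1-\rho)^{t-1}=\frac\rho{1-\rho}f_t(d-1).
\end{equation}
By~\eqref{eq:gauss}, we have $\E g(\be)=\beta_t(d)+\zeta\sum_{l=1}^df_t(d-l)\rho^{2l-1}$. Since
\begin{equation}\label{eq:ratio}
 \frac{f_t(j)}{f_t(j-1)}=\rho\Bigl(1+\frac{t-1}j\Bigr)\ge\rho,
\end{equation}
the sum over $l$ is at most $f_t(d-1)\sum_{l\ge1}\rho^l=\beta_t(d)\phi_t$. This proves~\eqref{eq:local}.

The tail of the negative binomial law is an incomplete beta integral:
\[
 \beta_t(d)=d\binom{t+d-1}d\int_0^\rho x^{d-1}(1-x)^{t-1}\,dx.
\]
Together with~\eqref{eq:difference}, this gives
\[
 \frac1{\phi_t}=(t+d-1)\rho^{-d}\int_0^\rho x^{d-1}\Bigl(\frac{1-x}{1-\rho}\Bigr)^{t-1}dx.
\]
Increasing $t$ by one multiplies the first factor by at most $1+1/t$ and the integral by at most $(1-\rho)^{-1}$. This proves~\eqref{eq:slow}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sector}]
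By independence, $\E G(\xi\bv_t^2)=\prod_{p\mid q}\E g_p(\be_p)$. For $p\le\epsilon^{-8}$, write $r=\exp(-\epsilon^8)$. Then
\[
 \E g_p(\be_p)=r^{d_p}\Bigl(1+O\Bigl((1-r)\sum_{l\ge1}r^{-l}p^{1/2-l}\Bigr)\Bigr)
 =r^{d_p}\bigl(1+O(\epsilon^8p^{-1/2})\bigr).
\]
The product of these factors has argument $O(\epsilon^4)$. The factors at the larger primes $p\equiv1\pmod4$ are nonnegative by~\eqref{eq:local}. None of these factors depends on $t$.

Taking products and sums over the remaining primes $p\mid q$, put
\[
 b_t=\prod_p\beta_{p,t}(d_p),\qquad\Phi_t=\sum_p\phi_{p,t},\qquad b=\sum_{t\ge t_0}w_tb_t>0.
\]
At these primes $\zeta_p$ is positive or purely imaginary, and $|\zeta_p|\le1$. By~\eqref{eq:local}, their contribution is $b_t\Pi_t$, where
\[
 1\le|\Pi_t|\le e^{\Phi_t},\qquad|\arg\Pi_t|\le\Phi_t.
\]
It suffices to show that $\Re\bigl(e^{i\alpha}\sum_tw_tb_t\Pi_t\bigr)>0$ whenever $|\alpha|\le2\epsilon$.

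We have $b_{t+1}/b_t=\prod_p(1-\phi_{p,t+1})^{-1}\ge e^{\Phi_{t+1}}$. For $t\ge t_0$, inequality~\eqref{eq:slow} gives $\Phi_{t+1}\ge(1-\epsilon^4)^2\Phi_t$. With $h=\lceil\epsilon^{-2}\rceil$, it follows that
\[
 w_{t+h}b_{t+h}\ge w_tb_t\exp\bigl(h((1-\epsilon)\Phi_t-\kappa)\bigr).
\]
Call $t$ \emph{bad} if $\Phi_t>\pi/2-3\epsilon$. In that case $\Phi_t\ge1$ and $(1-\epsilon)\Phi_t-\kappa\ge\epsilon\Phi_t$, so the last exponential is at least $e^{\Phi_t/\epsilon}\ge e^{\Phi_t}e^{1/\epsilon-1}$. Summing over bad $t$, we obtain
\[
 \sum_{t\text{ bad}}w_tb_te^{\Phi_t}\le e^{1-1/\epsilon}\,b.
\]
For every other $t$ we have $\Re(e^{i\alpha}\Pi_t)\ge\sin\epsilon$. Hence
\[
 \Re\Bigl(e^{i\alpha}\sum_tw_tb_t\Pi_t\Bigr)\ge\bigl(\sin\epsilon-2e^{1-1/\epsilon}\bigr)b>0
\]
when $\epsilon$ is small.
\end{proof}

\section{Passing from dilations to polynomials}\label{sec:poisson}
We use the following standard consequence of Poisson summation. If $Z\ge1$, $b/r$ is a reduced fraction, $\beta\in\R$, and $\tau=1-2i\beta Z^2$, then
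\begin{equation}\label{eq:theta}
 \frac1Z\sum_{x\in\Z}e^{-\pi x^2/Z^2}e\bigl((b/r+\beta)x^2\bigr)
 =G(b/r)\,\tau^{-1/2}+O\Bigl(\frac{\sqrt{r|\tau|}}Z\Bigr).
\end{equation}
Indeed, after splitting into classes modulo $r$, the zero frequency gives the main term. The frequency $\ell\ne0$ contributes at most $(2/(r|\tau|))^{1/2}\exp(-\pi Z^2\ell^2/(r|\tau|)^2)$, and these exponentials have sum at most $r|\tau|/Z$.

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
We may assume that $\delta$ is small, since otherwise $P=1$ will do. Put $H=\sqrt N/L$ and $U=(B/\delta)^{1/\epsilon}$. Below, $v$ and $v'$ lie in the support of $\lambda$, so $[v,v']\le HU^{-10}$. For $H/U\le h\le H$, define
\[
 S_{v,h}(\theta)=\frac vh\sum_{x\in\Z}e^{-\pi v^2x^2/h^2}e(\theta v^2x^2).
\]
This has the form~\eqref{eq:theta} with $Z=h/v\ge U^9$.

Fix $\theta\in\R$. Call $v$ \emph{major} if there is a rational $\xi$ such that $|\theta-\xi|\le U^4/H^2$ and $\xi v^2$ has denominator at most $U^4$. All major $v$ lead to the same $\xi$. Indeed, if $\xi'$ belongs to $v'$, then $\xi-\xi'$ has denominator at most $U^8[v,v']^2\le H^2U^{-12}$ and absolute value at most $2U^4/H^2$, so it is zero. The denominator of $\xi$ is at most $U^4v^2\le N$.

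Suppose that $v$ is not major. Dirichlet's theorem gives $\theta v^2=b/r+\beta$ with $r\le Z$ and $|\beta|\le1/(rZ)$, so the error in~\eqref{eq:theta} is $O(Z^{-1/2})$. Either $r>U^4$, or $|\beta|>U^4v^2/H^2$ and hence $|\tau|\ge U^2$. In both cases $S_{v,h}(\theta)\ll1/U$.

If at least one major dilation exists, then for every $v$ we have
\begin{equation}\label{eq:common}
 S_{v,h}(\theta)=G(\xi v^2)\bigl(1-2i(\theta-\xi)h^2\bigr)^{-1/2}+O(1/U).
\end{equation}
For major $v$, this is~\eqref{eq:theta} with $b/r=\xi v^2$. For the other $v$, the denominator of $\xi v^2$ exceeds $U^4$, and both sides are $O(1/U)$.

Next we average over $h$ to reduce the argument of the archimedean factor. Let $\mathbf x$ have the beta distribution with parameters $\epsilon/2$ and $(1-\epsilon)/2$. Euler's integral gives $\E(1-z\mathbf x)^{-1/2}=(1-z)^{-\epsilon/2}$ for $z\in i\R$. Also $\PP(\mathbf x<U^{-2})\ll U^{-\epsilon}\le\delta$. Put
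\[
 \mathbf h=H\max\bigl(\sqrt{\mathbf x},1/U\bigr),\qquad
 \mathcal B(\theta)=\E\sum_v\lambda_vS_{v,\mathbf h}(\theta).
\]
If no dilation is major, then $\mathcal B(\theta)\ll B/U\le\delta$. Otherwise, (i), (ii), and~\eqref{eq:common} give
\[
 \mathcal B(\theta)=C(\xi)\bigl(1-2i(\theta-\xi)H^2\bigr)^{-\epsilon/2}+O(\delta).
\]
The second factor has argument at most $\pi\epsilon/4$ in absolute value. By Proposition~\ref{prop:sector}, we conclude that $\Re\mathcal B(\theta)\ge-O(\delta)$ for every $\theta$. At $\theta=0$ we have $\xi=0$, so $\mathcal B(0)=1+O(\delta)$.

Delete from $\mathcal B$ the terms with $x=0$ or $v^2x^2>N$. This changes it by $O(BU^{-9}+Be^{-L^2})$, which is $O(\delta)$ because $B/\delta\le U\le H$. The real part of what remains is a cosine polynomial with frequencies among the positive squares up to $N$. Its coefficients have absolute sum $O(B)$, and they are nonnegative if the $\lambda_v$ are. Adding a large multiple of $\delta$ and dividing by the value at zero gives the witness.
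\end{proof}

\section{Extrapolating with small coefficients}\label{sec:small}
Here we thin out the large prime factors of $\bv_t$ until the product is small. We then recover the original model, approximately, by Newton's interpolation formula.

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Take $\epsilon=\epsilon_0$, so that $\kappa\ge1$ and $w_t\ll e^{-t}$. Let $c_1$ be a small absolute constant, put $C_0=4/c_1$, and let $c_0$ be small in terms of $c_1$. The terms with $t>2\log(1/\delta)$ contribute $O(\delta^2)$ to $C(\xi)$. Fix an integer $t$ with $t_0\le t\le2\log(1/\delta)$, and set
\[
 i_0=\Bigl\lfloor\log_2\frac{c_1L}{t^2}\Bigr\rfloor,\qquad
 \Delta=\Bigl\lfloor\log_2\frac1{\delta t^2}\Bigr\rfloor.
\]
Both integers are positive, and $\Delta\le2c_0\sqrt L$.

\emph{The weights.} Call $p$ \emph{small} if $\sqrt p\le2^{i_0+4}t$; this includes every $p\le\epsilon^{-8}$. For $i\ge i_0$, let \emph{block $i$} consist of the primes with $2^{i+4}t<\sqrt p\le2^{i+5}t$. Put $M_i=\lceil2^{i-i_0}\Delta/i\rceil$, and let $\cS$ be the finite set of sequences $k=(k_i)_{i\ge i_0}$ of nonnegative integers with $\sum_iik_i\le\Delta$. Note that $k_i\le M_i$ for $k\in\cS$.

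For $l\in\cS$, let $\mu_l$ be the law of the following random integer. Its exponents are independent. At small primes they are distributed as in $\bv_t$, and at a prime $p$ in block $i$ the exponent has law $f_{p,\,t_pl_i/M_i}$. Define the signed measure
\begin{equation}\label{eq:newton}
 \lambda^{(t)}=\sum_{k\in\cS}\ \sum_{0\le l\le k}\ \Bigl(\prod_i(-1)^{k_i-l_i}\binom{M_i}{k_i}\binom{k_i}{l_i}\Bigr)\mu_l.
\end{equation}

\emph{Accuracy.} Let $D$ have no small prime factors, and let $n_i$ be the number of its prime factors in block $i$, counted with multiplicity. Put $m_D(v)=\prod_{p\mid D}\binom{\nu_p(v)}{\nu_p(D)}$. By~\eqref{eq:factorial}, we have $\int m_D\,d\mu_l=R_D(l)$ for a polynomial $R_D$ with n\-on\-negative coefficients and degree $n_i$ in $l_i$. Since $t/(\sqrt p-1)\le2^{-i-3}$ in block $i$, its value at $M=(M_i)$ satisfies
\[
 R_D(M)=\E m_D(\bv_t)\le\prod_{p\mid D}\Bigl(\frac t{\sqrt p-1}\Bigr)^{\nu_p(D)}\le8^{-\Omega(D)}\,2^{-\sum_iin_i}.
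\]
Newton's formula expresses $R_D(M)$ as the sum, over $k\le n$, of $\prod_i\binom{M_i}{k_i}$ times the $k$th forward difference of $R_D$ at zero. All these terms are nonnegative, and $\int m_D\,d\lambda^{(t)}$ is the sum of those with $k\in\cS$. If $n\in\cS$, no term is omitted. If $n\notin\cS$, then $2^{-\sum in_i}\le\delta t^2$. In either case,
\[
 \Bigl|\int m_D\,d\lambda^{(t)}-\E m_D(\bv_t)\Bigr|\le\delta t^2\,8^{-\Omega(D)}.
\]
For each $p\mid q$ that is not small, expand $g_p(m)=\sum_{j\ge0}c_{p,j}\binom mj$ in forward differences. Then $|c_{p,0}|\le p^{-1/2}$ and $|c_{p,j}|\le2^j$. The resulting series can be integrated termwise, since $R_D(l)\le R_D(M)$. The small primes contribute the same independent factor, of modulus at most one, under each $\mu_l$ and under the law of $\bv_t$. Therefore
\begin{equation}\label{eq:accuracy}
 \Bigl|\int G(\xi v^2)\,d\lambda^{(t)}(v)-\E G(\xi\bv_t^2)\Bigr|
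 \le\delta t^2\prod_{\substack{p\mid q\\p\text{ not small}}}\Bigl(\frac1{\sqrt p}+\sum_{j\ge1}4^{-j}\Bigr)\le\delta t^2.
\end{equation}

\emph{The norm.} Let $B_t$ be the sum of the absolute values of the coefficients in~\eqref{eq:newton}, and put $\tau=4\Delta2^{-i_0}$. For $i_0\le i\le\Delta$ we have $2M_i\le\tau2^i/i$. Comparing with the coefficients of $\exp(\tau\sum_{i\ge1}x^i/i)=(1-x)^{-\tau}$, we obtain
\[
 B_t\le\sum_{k\in\cS}\prod_i\frac{(2M_i)^{k_i}}{k_i!}
 \le1+\sum_{m=1}^\Delta2^m\,\frac\tau m\prod_{1\le j<m}\Bigl(1+\frac\tau j\Bigr).
\]
Using $\log(1+x)\le\sqrt x$ and $\sum_{m\le\Delta}2^m/m\ll2^\Delta/\Delta$, we deduce that
\begin{equation}\label{eq:norm}
 B_t\ll1+2^{\Delta-i_0}\exp\bigl(4\Delta2^{-i_0/2}\bigr)\ll\frac{e^{t/2}}{\delta L}.
\end{equation}
Here we used $\Delta2^{-i_0/2}\le3c_0t/\sqrt{c_1}$ and the choice of $c_0$.

\emph{The size of the dilations.} Every prime occurring under $\mu_l$ satisfies
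\[
 \sqrt p\le32t\max(2^\Delta,2^{i_0})\le128/\delta.
\]
Thus~\eqref{eq:mgf} applies with $\sigma=1/\log(1/\delta)$. The primes $p\le\epsilon^{-8}$ contribute a bounded factor, since $\sigma\to0$ as $N\to\infty$. Hence, with implied constants independent of $c_1$,
\[
 \log\int v^\sigma\,d\mu_l(v)\ll1+\sigma t^2\Bigl(2^{i_0}+\sum_i\frac{2^il_i}{M_i}\Bigr)
 \le1+\sigma t^22^{i_0}\Bigl(1+\sum_i\frac{il_i}\Delta\Bigr)\ll1+c_1\sigma L.
\]
For small $c_1$ and $c_0$, Markov's inequality now gives
\begin{equation}\label{eq:size}
 \mu_l(\{v>N^{1/5}\})\ll e^{-\sigma L/10}\le\delta^2.
\end{equation}

Let $\lambda$ be the restriction of $\sum_{t_0\le t\le2\log(1/\delta)}w_t\lambda^{(t)}$ to $v\le N^{1/5}$. By~\eqref{eq:norm}, we have $\sum_v|\lambda_v|\ll1/(\delta L)$. By~\eqref{eq:accuracy}--\eqref{eq:size}, its complete sums are within $O(\delta)$ of $C(\xi)$. The least common multiples in question are at most $N^{2/5}$, so Proposition~\ref{prop:transfer} applies. Finally, if $\delta=C_0/L$, then $\Delta<i_0$ for every $t$. In that case $\cS=\{0\}$ and $\lambda\ge0$.
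\end{proof}

\section{Extrapolating with large coefficients}\label{sec:large}
For real $z\ge1$, let $\bv_{t,z}$ be the random formal product with independent exponents determined by
\[
 \PP(D\mid\bv_{t,z})=\PP(D\mid\bv_t)^z\qquad(D\in\N).
\]
When $z$ is large, this product mostly retains those prime powers that were nearly certain to divide $\bv_t$. We extrapolate from large $z$ back to $z=1$, using classical interpolation with a Blaschke product.

\begin{lemma}\label{lem:interpolation}
Let $M\ge2$ and $n\in\N$. There are $z_1,\dots,z_n\in[M,2M]$ and real $c_1,\dots,c_n$ such that
\[
 \sum_l|c_l|\le e^{4n},\qquad\Bigl|x-\sum_lc_lx^{z_l}\Bigr|\le e^{-n/M}\quad(0\le x\le1).
\]
\end{lemma}

\begin{proof}
Put $z_l=M(1+l/n)$ and $R(z)=\prod_l(z-z_l)/(z+z_l)$. Then $|R|=1$ on the imaginary axis, and $|R(1)|\le\prod_le^{-2/z_l}\le e^{-n/M}$. For $0<x\le1$, integrate
\[
 \frac{2R(1)\,x^z}{R(z)(z^2-1)}
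\]
along the imaginary axis and close the contour to the right. The sum of the residues has modulus at most $|R(1)|$. This sum is $x-\sum_lc_lx^{z_l}$, where $c_l=-2R(1)/(R'(z_l)(z_l^2-1))$. Moreover,
\[
 |c_l|\le\frac{4z_l}{z_l^2-1}\cdot\frac{(4n)^{n-1}}{(l-1)!\,(n-l)!},
 \qquad\text{so}\qquad
 \sum_l|c_l|\le\frac{3(8n)^{n-1}}{(n-1)!}\le e^{4n}.\qedhere
\]
\end{proof}

The following notation is also used in Appendix~\ref{sec:lower}. Assume~\eqref{eq:range}, let $T>0$ satisfy $AL\le T^2\le3AL$, and put
\[
 y=\frac{T^2}{A^2},\qquad Y=\frac y{\log y},\qquad x_p=\frac T{\sqrt p},\qquad
 \cP=\{p\equiv3\ (\mathrm{mod}\ 4):\ y/A^2<p\le y\}.
\]
Then $L/A\le y\le3L/A$, and $A\le x_p<A^2$ for $p\in\cP$. Since $A\le\frac12\log L$ and $A$ is large, we also have
\begin{equation}\label{eq:scales}
 3T\le e^A\sqrt L\le Y/2,\qquad AY\le y.
\end{equation}
Our estimates are uniform for $T$ in the stated range, and their constants do not depend on $A_0$.

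For $0\le j\le x$, let $I(j,x)=x-j+j\log(j/x)$, with $I(0,x)=x$. This function is homogeneous of degree one, and it is convex and decreasing in $j$. Stirling's formula gives
\begin{equation}\label{eq:stirling}
 e^{-x}x^j/j!\asymp j^{-1/2}e^{-I(j,x)}\qquad(1\le j\le x).
\end{equation}
For $p\le y$, define $J_p\in[0,x_p)$ by $I(J_p,x_p)=A$. Since $I(j,x)\le x(1-j/x)^2$, we have
\begin{equation}\label{eq:gap}
 1-J_p/x_p\ge\sqrt{A/x_p}.
\end{equation}

\begin{lemma}\label{lem:core}
We have $\sum_{p\in\cP}J_p\log p=T^2/(4A)+O(y)$.
\end{lemma}

\begin{proof}
Since $J_p\le x_p$, we may include the primes $p\equiv3\pmod4$ up to $y/A^2$ at a cost $O(T\sqrt y/A)=O(y)$. Extend $J_p$ to a decreasing function $J(z)$ of real $z\in(0,y]$. It vanishes at $y$ and is at most $T/\sqrt z$. The prime number theorem for the progression $3\pmod4$, with error $O(z/\log(z+2))$, and partial summation show that the enlarged sum is
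\[
 \frac12\int_0^yJ(z)\,dz+O\Bigl(\int_0^y\frac{J(z)}{\log(z+2)}\,dz\Bigr).
\]
The error is $O(T\sqrt y/\log y)=O(AY)=O(y)$. With $k(u)=1-u+u\log u$, the graph of $J$ is parametrized by $z=yk(u)^2$ and $J=Au/k(u)$ for $0\le u<1$. The main term is therefore
\[
 Ay\int_0^1u\log(1/u)\,du=\frac{Ay}4=\frac{T^2}{4A}.\qedhere
\]
\end{proof}

For the rest of this section, take $\epsilon=1/A$. Put $j_p=\lceil J_p+x_p/A\rceil$ for $p\in\cP$ and $j_p=0$ otherwise, and let $W=\prod_pp^{j_p}$. Since $\sum_{p\le y}(1+x_p/A)\log p\ll y$, Lemma~\ref{lem:core} gives
\begin{equation}\label{eq:W}
 \log W=T^2/(4A)+O(y).
\end{equation}
We show that, for large $z$, all the products $\bv_{t,z}$ are close to being divisors of this one integer. For a large absolute constant $C_1$, set
\[
 \omega_t=\max(1/2,\,t/T),\qquad M_t=C_1\sqrt A\,e^{\omega_tA}.
\]

\begin{lemma}\label{lem:concentration}
Let $1\le t\le T$, $z\ge M_t$, and $\sigma=1/\log y$. Then
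\[
 \E\Bigl(\frac{\bv_{t,z}}{(\bv_{t,z},W)}\Bigr)^\sigma\le e^{O(Y)}.
\]
In particular, $\bv_{t,z}$ is almost surely an integer.
\end{lemma}

\begin{proof}
By monotonicity in $t$, we may suppose that $t=\omega T$ with $1/2\le\omega\le1$. Let $\be_p$ now denote the exponent of $p$ in $\bv_{t,z}$, and put $E_p=\E p^{\sigma(\be_p-j_p)_+}$. We must show that $\sum_p\log E_p\ll Y$. If
\begin{equation}\label{eq:geometric}
 \PP(\be_p\ge j_p+l)\le s_p^l\quad(l\ge1),\qquad s_pp^\sigma\le1/2,
\end{equation}
then $E_p\le1+2s_pp^\sigma$. We will also use that the ratios in~\eqref{eq:ratio} are nonincreasing in $j$. This makes $f_{p,t}(j)/\beta_{p,t}(j)$ nondecreasing, and hence
\begin{equation}\label{eq:hazard}
 \beta_{p,t}(j+l)\le(1-f_{p,t}(j))^l\qquad(j,l\ge0).
\end{equation}

If $p\le A^8$ or $p\equiv1\pmod4$, then~\eqref{eq:geometric} holds with $s_p=p^{-3}$, because $z\ge e^{A/2}$. These primes contribute $O(1)$. We divide the other primes into three ranges.

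For $p\le y/A^2$, we use only $z\ge1$ and~\eqref{eq:mgf}. The total contribution is $O(\sigma T\sqrt y/A)=O(Y)$.

For $p>y/A^2$, write $x=x_p$. Since $t/p\le1$, we have
\begin{equation}\label{eq:compare}
 f_{p,t}(j)\ge\frac{(t\rho)^j}{j!}(1-\rho)^t\gg e^{-\omega x}\frac{(\omega x)^j}{j!}\qquad(j\ge0).
\end{equation}
Suppose first that $p\in\cP$. Put $J'=J_p+x/A$ and $j=\lceil\omega J'\rceil\le j_p$. By~\eqref{eq:gap} and $x<A^2$, we have $1-J'/x\ge\frac12\sqrt{A/x}$. Thus $x-J'\ge A/2$ and $1\le j\le\omega x$. By monotonicity, homogeneity, and convexity,
\[
 I(j,\omega x)\le\omega I(J',x)\le\omega\Bigl(A-\frac xA\log\frac x{J'}\Bigr)\le\omega A-\frac14\sqrt{\frac xA}.
\]
Now~\eqref{eq:stirling} and~\eqref{eq:compare} give
\[
 f_{p,t}(j)\gg x^{-1/2}e^{\sqrt{x/A}/4}e^{-\omega A}\gg A^{-1/2}e^{-\omega A}.
\]
For large $C_1$ we obtain $zf_{p,t}(j)\ge2$. By~\eqref{eq:hazard}, condition~\eqref{eq:geometric} holds with $s_p=e^{-2}$. So $E_p\le2$, and $\cP$ contributes $O(Y)$.

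Finally, suppose that $p>y$, so that $x<A$. Taking $j=0$ in~\eqref{eq:compare} gives $zf_{p,t}(0)\ge2e^{\omega(A-x)}$. For $p\le4y$ we again get $E_p\le2$. For $p>4y$, we have $x<A/2$ and $1-f_{p,t}(0)\le x$. Hence
\[
 (1-f_{p,t}(0))^z\le x^4(1-f_{p,t}(0))^{z/2}\le A^4(y/p)^2\exp(-e^{A/4})\le(y/p)^2.
\]
Thus~\eqref{eq:geometric} holds with $s_p=(y/p)^2$, and $s_pp^\sigma\le e\,(y/p)^{3/2}$. The sum of this bound over $p>4y$ is $O(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Put $n=\lceil8C_1e^A\sqrt L\rceil$, so that $n\ll Y$. For each integer $t_0\le t\le T$, Lemma~\ref{lem:interpolation} with $M=M_t$ supplies nodes $z_{t,l}$ and coefficients $c_{t,l}$. Its error is at most $e^{-\kappa(T-t)}$, since
\[
 \frac n{M_t}\ge8\sqrt{L/A}\,e^{(1-\omega_t)A}\ge8\sqrt{AL}\,(1-\omega_t)\ge2(T-t).
\]
Consequently, for every $D\in\N$,
\begin{equation}\label{eq:divisibility}
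 \Bigl|\PP(D\mid\bv_t)-\sum_lc_{t,l}\,\PP(D\mid\bv_{t,z_{t,l}})\Bigr|\le e^{-\kappa(T-t)}.
\end{equation}

By Lemma~\ref{lem:concentration}, \eqref{eq:scales}, and Markov's inequality, there is an absolute constant $C_2$ such that each $\bv_{t,z_{t,l}}$ lies in
\[
 \mathcal V=\{v\in\N:\ v/(v,W)\le e^{C_2y}\}
\]
with probability at least $1-e^{-4n-2T}$. Define
\[
 \lambda_v=1_{\mathcal V}(v)\sum_{t_0\le t\le T}w_t\sum_lc_{t,l}\,\PP(\bv_{t,z_{t,l}}=v).
\]
Condition (i) of Proposition~\ref{prop:transfer} holds with $B=e^{4n}$.

For (ii), let $\xi$ have denominator $q\le N$. Write each factor in~\eqref{eq:factor} as
\[
 g_p(\nu_p(v))=g_p(0)+\sum_{j=1}^{d_p}\bigl(g_p(j)-g_p(j-1)\bigr)1_{p^j\mid v}.
\]
This gives $G(\xi v^2)=\sum_{D\mid q}u_D1_{D\mid v}$, where
\[
 \sum_D|u_D|\le\prod_{p\mid q}\bigl(1+O(p^{-1/2})\bigr)\le\exp\bigl(O(\sqrt L/\log L)\bigr).
\]
The last step follows by treating $p\le L$ separately and noting that at most $L/\log L$ larger primes divide $q$. We now combine~\eqref{eq:divisibility} with the errors from restricting to $\mathcal V$ and omitting $t>T$:
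\[
 \Bigl|\sum_v\lambda_vG(\xi v^2)-C(\xi)\Bigr|
 \le e^{O(\sqrt L/\log L)}\,Te^{-\kappa(T-t_0)}+e^{-2T}+e^{-\kappa(T-t_0)}.
\]
Here $\kappa=\pi/2-8/A$, and each of $t_0$, $\log T$, and $\sqrt L/\log L$ is $O(T/A)$. Thus (ii) holds with $\delta=\exp(-\pi T/2+C_3T/A)$ for an absolute constant $C_3>0$.

For (iii), any $v,v'\in\mathcal V$ satisfy $[v,v']\le We^{2C_2y}$. By~\eqref{eq:scales}, we have $10A\log(B/\delta)+\log L\ll y$. In view of~\eqref{eq:W}, condition (iii) therefore holds provided that
\[
 \frac{T^2}{4A}+\frac{C_4L}A\le\frac L2
\]
for a certain absolute constant $C_4$. We take $T^2=2L(A-2C_4)$, which is in the permitted range when $A_0\ge4C_4$. Then $T=\sqrt{2AL}+O(\sqrt{L/A})$, and Proposition~\ref{prop:transfer} gives the required witness.
\end{proof}

\appendix
\section{The consequences for measures and for sets}
We use the duality between witnesses and measures from~\cite{KM,Ruz}, adapted to allow nonzero Fourier coefficients.

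\begin{proof}[Proof of Corollary~\ref{cor:measure}]
Let $m\le1$ be the minimum of $a_0+\eta\sum_{n\ge1}|a_n|$ over all witnesses. We claim that $\Gamma(N,\eta)=m$. One inequality is~\eqref{eq:vdc}.

For the other, consider the measures $\mu=m\delta_0+(1-m)\nu$, where $\nu$ is an even probability measure. Their vectors $(\widehat\mu(n^2))_{1\le n\le\sqrt N}$ are real and form a compact convex set. Suppose that this set misses the cube with sides $[-\eta,\eta]$. A separating hyperplane gives $R(\theta)=\sum_{n\ge1}c_n\cos(2\pi n^2\theta)$, with $n\le\sqrt N$, such that
\[
 mR(0)+(1-m)R(\theta)>\eta\sum_{n\ge1}|c_n|\qquad(\theta\in\T).
\]
With $r=-\min R\ge0$, we obtain $m(R(0)+r)>r+\eta\sum|c_n|$. The witness $(R+r)/(R(0)+r)$ then contradicts the definition of $m$. This proves the claim.

Since $a_0+\eta\sum_{n\ge1}|a_n|\ge\max(a_0,\eta\|P\|)$, it follows that
\[
 \inf_{K\ge1}\max\{\gamma(N,K),\eta K\}\le\Gamma(N,\eta)\le\inf_{K\ge1}\bigl(\gamma(N,K)+\eta K\bigr).
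\]
Theorem~\ref{thm:small} now gives the first assertion; for the upper bound take $K=\max(1,(\eta L)^{-1/2})$. For $\eta>0$ we also get
\[
 \gamma(N,1/\eta)\le\Gamma(N,\eta)\le\gamma(N,\eta^{-1/2})+\eta^{1/2}.
\]
The values of $A$ for $K=1/\eta$ and $K=\eta^{-1/2}$ differ by $O(1)$. For the former value,
\[
 \tfrac12\log(1/\eta)\ge\tfrac12(e^A-2)\sqrt L\ge\pi\sqrt{AL/2}-O\bigl(\sqrt{L/A}\bigr).
\]
Thus Theorem~\ref{thm:main} gives the second assertion. For $\eta=0$, the claim says that $\Gamma(N,0)=\gamma(N,\infty)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
Put $M=2N+1$. Give the point $r/M$, for $0\le r<M$, the mass $(M|\cA|)^{-1}|\sum_{a\in\cA}e(ar/M)|^2$. By orthogonality, this defines a probability measure $\mu$ with
\[
 \mu(\{0\})\ge\alpha/3,\qquad\widehat\mu(n^2)=|\cA\cap(\cA+n^2)|/|\cA|\quad(1\le n\le\sqrt N).
\]
Let $\eta$ be a small constant multiple of $\min(\alpha,\alpha^2L)$. If $c$ is small enough, then Corollary~\ref{cor:measure} gives $\Gamma(N,\eta)<\alpha/3$. Hence $\widehat\mu(n^2)>\eta$ for some $n$.
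\end{proof}

\section{Proof of the lower bounds}\label{sec:lower}
For a witness $P$ and $D\in\N$, put
\[
 b(D)=a_0+\sum_{\substack{1\le n\le\sqrt N\\D\mid n}}a_n.
\]
The first argument adapts the one used for nonnegative coefficients; see~\cite{Sli,NS}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:small}]
Let $\|P\|\le K$. We may assume that $a_0$ is small. For $p\equiv1\pmod4$, averaging $P(a/p)$ over the quadratic nonresidues $a$ gives
\[
 0\le b(p)-\frac{1-b(p)}{\sqrt p-1},\qquad\text{that is,}\qquad b(p)\ge p^{-1/2}.
\]
Thus $\sum_{n\ge1,\,p\mid n}|a_n|\ge a_0$ for every such $p\le(2a_0)^{-2}$. Multiplying by $\log p$ and summing, we obtain $1/a_0\ll\sum_{n\ge1}|a_n|\log n\le KL$.
\end{proof}

For Theorem~\ref{thm:main}, we prove the counterpart of Proposition~\ref{prop:large}.

\begin{proposition}\label{prop:lower}
Assume~\eqref{eq:range}. Then
\[
 \gamma\bigl(N,\exp(e^A\sqrt L)\bigr)\ge\exp\bigl(-\pi\sqrt{AL/2}-O(\sqrt{L/A})\bigr).
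\]
If $e^A=\sqrt L/(\log L)^2$, the same lower bound holds for $\gamma(N,\infty)$.
\end{proposition}

This completes the proof of Theorem~\ref{thm:main}. Indeed, if the quantity $A$ in~\eqref{eq:A} is large, we apply the proposition with $\log(e^A-2)$ in place of $A$. If it is bounded, we apply the proposition with a large constant and use monotonicity in $K$.

We keep the notation $T,y,Y,x_p,J_p,\cP$ of Section~\ref{sec:large}. For complex $x$, define
\[
 \varpi_l(x)=e^{-x}\frac{x^l}{l!},\qquad Q_j(x)=\sum_{0\le l<j}\varpi_l(x).
\]
Thus $Q_j=0$ for $j\le0$, and $Q_{l+1}'=-\varpi_l$. Let
\[
 \Sigma=\{u\in\mathbb C:\ \Re u>A^4,\ |\Im u|<1-1/A\}.
\]

\begin{lemma}\label{lem:measure}
Let $p\in\cP$, $1\le j\le A^2$, $0<s\le1/2$, and $u\in\Sigma$. There is a probability measure $\mu$ on $\T$ with
\[
 \widehat\mu(n^2)=1-sQ_{j-\nu_p(n)}(u/\sqrt p)\qquad(n\ge1).
\]
If $u$ is real, it satisfies $\mu(\{0\})\ge1-sQ_j(u/\sqrt p)$.
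\end{lemma}

\begin{proof}
We use the building blocks of~\cite[Appendix~B]{FL}. For $k\ge0$ and real $|\tau|\le p^{-1/2}$, let $\sigma_{k,\tau}$ be the probability measure giving mass
\[
 p^{-2k-1}\Bigl(1+\tau\sqrt p\,\Bigl(\frac ap\Bigr)\Bigr)
\]
to $a/p^{2k+1}$ for $0\le a<p^{2k+1}$. Since $p\equiv3\pmod4$, the Gauss sum of the Legendre symbol is $i\sqrt p$. Hence $\widehat\sigma_{k,\tau}(n^2)$ equals $0$, $i\tau$, or $1$ according as $\nu_p(n)$ is less than, equal to, or greater than $k$.

Put $x=\Re u/\sqrt p$. For $0\le l<j$ and real $|h|\le1$,
\[
 \varpi_l(x+ih/\sqrt p)=\varpi_l(x)\,e^{-ih/\sqrt p}\Bigl(1+\frac{ih}{\Re u}\Bigr)^l=\varpi_l(x)\bigl(1+O(A^{-2})\bigr).
\]
So the numbers $m_l=\Re\varpi_l(u/\sqrt p)$ are positive, and $\sum_{l<j}m_l\le2$. Integrating $Q_{l+1}'$ vertically from $x$ gives
\[
 |\Im Q_{l+1}(u/\sqrt p)|\le\frac{1-1/A}{\sqrt p}\,\varpi_l(x)\bigl(1+O(A^{-2})\bigr)\le\frac{m_l}{\sqrt p}.
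\]
We may therefore put $\tau_l=-\Im Q_{l+1}(u/\sqrt p)/m_l$ and
\[
 \mu=\Bigl(1-s\sum_{l<j}m_l\Bigr)\delta_0+s\sum_{l<j}m_l\,\sigma_{j-1-l,\tau_l}.
\]
If $\nu_p(n)\ge j$, then $\widehat\mu(n^2)=1$. If $\nu_p(n)=j-1-r$ with $r\ge0$, then
\[
 \widehat\mu(n^2)=1-s\sum_{l\le r}m_l+is\,m_r\tau_r=1-sQ_{r+1}(u/\sqrt p).
\]
The coefficient of $\delta_0$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
This time put $j_p=\lfloor J_p\rfloor$ for $p\in\cP$. Let $C_5\ge4$ be a large absolute constant. By Lemma~\ref{lem:core}, we can choose $T$ with $T^2=2L(A+O(1))$ such that $\sum_{p\in\cP}j_p\log p\ge L/2+C_5y$. This $T$ is in the permitted range when $A_0$ is large. Since every $p\in\cP$ is at most $y$, it follows that
\begin{equation}\label{eq:deficiency}
 \sum_{p\in\cP}(j_p-\nu_p(n))_+\ge C_5Y\qquad(1\le n\le\sqrt N).
\end{equation}
Set $s=e^A\sqrt L/Y$, which is at most $1/2$ by~\eqref{eq:scales}. For a witness $P$, consider the entire function
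\[
 F(u)=a_0+\sum_{1\le n\le\sqrt N}a_n\prod_{p\in\cP}\prod_{j=1}^{j_p}\bigl(1-sQ_{j-\nu_p(n)}(u/\sqrt p)\bigr).
\]
For $u\in\Sigma$, let $\mu_u$ be the convolution of the measures in Lemma~\ref{lem:measure} over these pairs $(p,j)$. Then
\[
 \Re F(u)=\int_\T P\,d\mu_u\ge0.
\]
We compare the values of $F$ at $T$ and at $u_1=A^4+1$.

\emph{The value at $T$.} The mass of $\mu_T$ at zero gives
\[
 F(T)\ge\exp\Bigl(-2s\sum_{p\in\cP}\sum_{j=1}^{j_p}Q_j(x_p)\Bigr).
\]
If $j_p\ge1$, then $\varpi_{j_p}(x_p)\ll J_p^{-1/2}e^{-A}$ by~\eqref{eq:stirling}. Using~\eqref{eq:gap}, we obtain
\[
 \sum_{j=1}^{j_p}Q_j(x_p)=\sum_{r=1}^{j_p}r\,\varpi_{j_p-r}(x_p)
 \le\varpi_{j_p}(x_p)\sum_{r\ge1}r\Bigl(\frac{J_p}{x_p}\Bigr)^r
 \le\varpi_{j_p}(x_p)\frac{J_p}A\ll\frac{e^{-A}}{\sqrt A}\Bigl(\frac yp\Bigr)^{1/4},
\]
since $J_p\le x_p=A\sqrt{y/p}$. Now $\sum_{p\le y}(y/p)^{1/4}\ll Y$, so $F(T)\ge\exp(-O(\sqrt{L/A}))$.

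\emph{Harnack's inequality.} A nonnegative harmonic function $h$ on the right half-plane satisfies $h(x)\ge(x/x')h(x')$ for real $0<x\le x'$. With $k=\pi/(2-2/A)$, the map $u\mapsto\sinh(k(u-A^4))$ takes $\Sigma$ conformally onto that half-plane. Therefore
\begin{equation}\label{eq:harnack}
 F(u_1)\ge\frac{\sinh k}{\sinh(k(T-A^4))}\,F(T)\ge\exp\Bigl(-\frac\pi2T-O\bigl(\sqrt{L/A}\bigr)\Bigr).
\end{equation}
Since $T=\sqrt{2AL}+O(\sqrt{L/A})$, it remains to show that $F(u_1)\le a_0+e^{-3T}$.

\emph{The value at $u_1$ for bounded norm.} Suppose that $\|P\|\le\exp(e^A\sqrt L)=e^{sY}$. For $p\in\cP$ and $j\ge1$, we have $1\ge Q_j(u_1/\sqrt p)\ge e^{-u_1/\sqrt p}\ge1/2$. By~\eqref{eq:deficiency} and~\eqref{eq:scales},
\[
 F(u_1)\le a_0+e^{sY}(1-s/2)^{C_5Y}\le a_0+e^{-sY}\le a_0+e^{-3T}.
\]

\emph{The value at $u_1$ for unrestricted norm.} Now suppose that $e^A=\sqrt L/(\log L)^2$. Then $Y\le(6+o(1))L/(\log L)^2$, so $s\ge1/7$. Choose $P$ with $a_0=\gamma(N,\infty)$. For each $D$, the polynomial
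\[
 \frac1{D^2}\sum_{r\bmod D^2}P\Bigl(\theta+\frac r{D^2}\Bigr)=a_0+\sum_{\substack{1\le n\le\sqrt N\\D\mid n}}a_n\cos(2\pi n^2\theta)
\]
is nonnegative and takes the value $b(D)$ at zero. Minimality of $a_0$ forces $b(D)\le1$. Also $b(D)=a_0$ when $D>\sqrt N$.

For $p\in\cP$, the function $m\mapsto\prod_{j=1}^{j_p}(1-sQ_{j-m}(u_1/\sqrt p))$ is nondecreasing on $\{0,\dots,j_p\}$ and equals one at $j_p$. It is thus the distribution function of a random variable $\mathbf m_p$ on this set, and
\[
 \PP(j_p-\mathbf m_p\ge r)\le(1-s/2)^r\le e^{-r/14}.
\]
Take the $\mathbf m_p$ to be independent, and put $\mathbf D=\prod_{p\in\cP}p^{\mathbf m_p}$. The coefficient of $a_n$ in $F(u_1)$ is $\PP(\mathbf D\mid n)$, so
\[
 F(u_1)=\E\,b(\mathbf D)\le a_0+\PP(\mathbf D\le\sqrt N).
\]
We have $\E e^{(j_p-\mathbf m_p)/28}\ll1$ and $|\cP|\ll Y$. By~\eqref{eq:deficiency} and Markov's inequality,
\[
 \PP(\mathbf D\le\sqrt N)\le\exp\bigl(O(Y)-C_5Y/28\bigr)\le e^{-Y}\le e^{-3T},
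\]
provided that $C_5$ is large enough. Together with~\eqref{eq:harnack}, this proves the proposition.
\end{proof}

\end{document}
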